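\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Dfi}{Definition}[section]
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\vec{\Phi}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}
\title{The Regularity of Conformal Target Stationary Maps\\ for Elliptic Integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}
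\maketitle

{\bf Abstract : }{\it Consider a continuous weakly conformal $W^{1,2}$ map from a closed Riemann surface into a three-manifold, equipped with a bounded multiplicity. Suppose that it sends each sub-domain to a varifold which is stationary for a given even elliptic integrand. We prove that the map is a branched immersion and that the multiplicity is constant. We assume no stability, no bound on the area ratios and no closeness of the integrand to the area. As a consequence, isolated singularities of anisotropic minimal surfaces of finite genus are removable.}

\medskip
\noindent{\bf Math. Class. 49Q05, 49Q20, 53A10, 58E12, 30C65}

\section{Introduction}

Rivi\`ere's viscosity method \cite{Ri1} attaches to a min-max problem for the area a weakly conformal $W^{1,2}$ map and a multiplicity. Almost every sub-domain is sent to a varifold which is stationary away from the image of its boundary. Such a map is a branched minimal immersion. This was proved in \cite{Ri2} for constant multiplicity, and by Pigati and Rivi\`ere \cite{PR} for bounded integer multiplicity. Both proofs rest on the monotonicity formula. In particular, it gives the upper bound on area ratios which turns test functions on the target into test functions on the domain.

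Allard \cite{Al1} showed that this formula essentially characterizes the area among parametric integrands. For other integrands, Michael--Simon inequalities \cite{FT,DGPR} and an $\ep$-regularity theorem at points of density one \cite{DFT} have been obtained recently. Upper bounds on area ratios are missing, and their absence is the main difficulty of the anisotropic min-max theory \cite{DDL,DHW}. The purpose of this work is to show that in dimension three the topology of the domain can replace the monotonicity formula. We first fix the terminology.

\begin{Dfi}
An {\bf even elliptic integrand} on a Riemannian three-manifold $N^3$ is a smooth positive function $F$ of unoriented tangent planes with the following property. In a chart, write its integral over a surface as $\int F(q,n)\,d\cH^2$, where $\cH^2$ and the unit normal $n$ are Euclidean, and extend $F(q,\cdot)$ to an even $1$-homogeneous function. Then $D_n^2F(q,n)$ is positive definite on $n^\perp$. Immersions which are critical for this integral are called {\bf $F$-minimal}.\hfill$\Box$
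\end{Dfi}

\begin{Dfi}\label{df-2}
Let $\Sigma$ be a Riemann surface, let $\bP:\Sigma\to N^3$ be continuous, weakly conformal and of class $W^{1,2}_{loc}$, and let $\theta\in L^\infty(\Sigma)$, $\theta\ge1$. The pair $(\bP,\theta)$ is {\bf target stationary} if, for every open $V\Subset\Sigma$, the varifold given by $\bP|_V$ with multiplicity $\theta$ is stationary for $F$ in $N^3\setminus\bP(\p V)$.\hfill$\Box$
\end{Dfi}

Since $\bP$ is continuous, it is equivalent to ask this for almost every smooth domain, as in \cite{Ri2,PR}. Our main result is the following.

\begin{Th}\label{th-1}
Let $F$ be an even elliptic integrand on $N^3$, and let $(\bP,\theta)$ be target stationary on a connected Riemann surface $\Sigma$, with $\bP$ nonconstant. Assume that $\Sigma$ is closed, or more generally that the connected components of the fibers of $\bP$ are compact. Then $\theta$ is constant and $\bP$ is a branched $F$-minimal immersion.

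Precisely, $\bP$ is a smooth $F$-minimal immersion outside a discrete set. Near a point of this set, in a conformal coordinate $z$ centered there, $\bP\in W^{2,2}$, $|d\bP|$ is comparable to $|z|^m$ for an integer $m\ge1$, and the tangent plane extends H\"older continuously.\hfill$\Box$
\end{Th}

Already for the area this contains the three-dimensional case of the main theorems of \cite{Ri2,PR}, with a different proof, and $\theta$ need not be an integer. For general $F$, the earlier results known to us on conformal maps concern minimizers and require a perfect dominance function \cite{HM}. We stress the restrictions: the target has dimension three, $F$ is even, and continuity is a hypothesis. For the area, continuity follows from the monotonicity formula \cite{PR}.

We say that a surface has finite genus if it is planar outside a compact set.

\begin{Th}\label{th-2}
Let $F$ be an even elliptic integrand, let $W$ be a neighborhood of $p\in N^3$, and let $M$ be an $F$-minimal surface of finite genus, properly immersed in $W\setminus\{p\}$. Then near $p$ the surface $M$ consists of finitely many punctured discs, each of which extends to a branched $F$-minimal immersion. If $M$ is embedded, its closure in $W$ is a smooth embedded surface.\hfill$\Box$
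\end{Th}

No bound on the area or on the curvature is assumed. The embedded case with finite total curvature goes back to White \cite{Wh}. De Rosa, Halavati and Wang \cite{DHW} remove isolated singularities of stable surfaces when $F$ satisfies an ellipticity bound or a pinching condition. For other integrands their Simon--Smith construction leaves one possibly singular point. By theorem~\ref{th-2} this point is removable, for every even elliptic integrand, as soon as the smooth part has finite genus. That genus bound is the role of Simon's lifting lemma, which we do not treat here.

\medskip

The proof goes as follows. Foliations by $F$-minimal discs provide height functions. We complete each of them to a map $w=u+iv$ into $\C$. This map is not known to be Sobolev, but its local degrees are positive. Where a circle of such maps has degree one, a parity argument shows that the surface is a Lipschitz graph. This gives the partial regularity, whatever the multiplicity. We then touch the singular set by a geodesic ball of the regular set, and blow up so that the ball becomes a half-plane. The image of this half-plane by $w$ is a half-plane of $\C$, which no other part of the surface may enter. This forces the area ratios to be bounded and the blow-up to be flat.

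Several ingredients are borrowed. The test fields $D_nF(e)$ are those of Allard \cite{Al2}. The link with quasiconformal maps goes back to Jenkins \cite{Je}. The passage from height functions without critical points to graphs is in the spirit of the Rad\'o--Kneser--Choquet theorem, see \cite{AN}. Conjugate functions are built from level sets of metric surfaces by Rajala \cite{Ra}. The use of planarity to exclude junctions comes from \cite{PR}.

\section{The conjugate functions.}

In sections II and III, and until the proof of theorem~\ref{th-2}, $(\bP,\theta)$ is as in theorem~\ref{th-1}.

\subsection{The first variation.}

We work in a fixed chart of $N^3$. Balls $B_r(p)$, gradients $Dg$, lengths and curvatures are Euclidean. The constants $c,C>0$ depend only on $F$, the metric, the chart and $\|\theta\|_\infty$. Put
\[
d\mu=\theta\,|\p_1\bP\times\p_2\bP|\,dx^2,\qquad n=\frac{\p_1\bP\times\p_2\bP}{|\p_1\bP\times\p_2\bP|}\,.
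\]
By conformality $d\mu$ is comparable to $|d\bP|^2dx^2$. For a Sobolev function $\phi$ on $\Sigma$, the tangential gradient $\nabla\phi\perp n$ is defined $\mu$-a.e. by $d\phi=\nabla\phi\cdot d\bP$.

The {\it class} of $x\in\Sigma$ is the component of $\bP^{-1}(\bP(x))$ containing $x$. We denote by $U_r(x)$ the component of $\bP^{-1}(B_r(\bP(x)))$ containing $x$. For small $r$ these sets are relatively compact, and they form a basis of neighborhoods of the class. Since $\bP$ is nonconstant, $\mu(U_r(x))>0$.

Let $\xi=D_nF$. For a vector field $X$ set
\[
h_X=D_qF\cdot X+F\dv X-n\cdot(\xi\cdot D)X,\qquad T_X=FX-(X\cdot n)\,\xi=n\times(X\times\xi).
\]
These are even functions of $n$. The first variation along $X$ is the integral of $h_X$, and $h_{gX}=g\,h_X+T_X\cdot Dg$. For a unit vector $e$, ellipticity and evenness give $|\xi(q,e)\cdot n|\le F(q,n)-c|n\times e|^2$. Hence
\be\label{ell}
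e\cdot T_X\ge c\,|n\times e|^2,\qquad |T_X|\le C\,|n\times e|\qquad\mbox{when }X=\xi(q,e).
\ee

A compactly supported function $\phi$ on $\Sigma$ is {\it admissible} if for every $x$ there is $r>0$ such that, on $U_r(x)$, $\phi$ is a Lipschitz function of $\bP$. A fine partition of unity on the target and a mollification show that
\be\label{var}
\int(T_X\cdot\nabla\phi+h_X\,\phi)\,d\mu=0
\ee
for admissible $\phi$. By truncation, (\ref{var}) also holds for $\phi={\bf 1}_V\,g\circ\bP$, if $V\Subset\Sigma$ is open, $g$ is Lipschitz and $g\circ\bP=0$ on $\p V$.

\begin{Lm}\label{lm-growth}
There are $\delta,r_0>0$ such that, if $V\Subset\Sigma$ is open, $\bP(\p V)\cap B_r(p)=\emptyset$ and $s\le r\le r_0$, then
\[
\mu\big(V\cap\bP^{-1}(B_s(p))\big)\le C\,(s/r)^{1+\delta}\,\mu\big(V\cap\bP^{-1}(B_r(p))\big).
\]
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-growth}.} Take $p=0$. Let $\psi$ be smooth, odd and nondecreasing, with $\psi'=1$ on $[-1,1]$ and $\psi'=0$ outside $[-2,2]$. Consider the bounded field
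\be\label{Y}
Y(q)=\int_{S^2}\psi(e\cdot q/s)\,\xi(0,e)\,de .
\ee
The bands $\{|e\cdot q|<s\}$ and $\{|e\cdot q|<2s\}$ have area comparable to $s/(s+|q|)$, and the mean of $|n\times e|^2$ on the first one is at least $c$. By (\ref{ell}), $h_Y\ge c/(s+|q|)-C$, and the last term is absorbed if $r_0$ is small. Let $I(\rho)$ be the integral of $(s+|\bP|)^{-1}d\mu$ over $V\cap\bP^{-1}(B_\rho)$. Cutting $Y$ off between the radii $\rho/2$ and $\rho$ gives
\[
I(\rho/2)\le C\rho^{-1}\mu\big(V\cap\bP^{-1}(B_\rho\setminus B_{\rho/2})\big)\le C\,\big(I(\rho)-I(\rho/2)\big)\qquad\mbox{for }s\le\rho\le r.
\]
Thus $I(\rho/2)\le 2^{-\delta}I(\rho)$, and the lemma follows by iteration.\fin

\begin{Lm}\label{lm-barrier}
Let $V\Subset\Sigma$ be open. Let $g$ be smooth near $\bP(\overline V)$, with $Dg\neq0$ and $\dv\xi(q,Dg)>0$. Then the maximum of $g\circ\bP$ on $\overline V$ is attained on $\p V$.
\end{Lm}
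\noindent{\bf Proof of lemma~\ref{lm-barrier}.} Let $X=\xi(q,Dg)$. When $n=Dg/|Dg|$, homogeneity gives $n\cdot\p_iX=\p_{q_i}F$, so that $h_X=F\dv X>0$. Hence $h_X\ge c-C|\nabla(g\circ\bP)|$, with constants now depending on $g$. If the lemma fails, take $\phi={\bf 1}_V(g\circ\bP-t)_+$ with $t$ slightly below the maximum. Then
\[
0\ge\int\big(c|\nabla\phi|^2+c\,\phi-C\phi|\nabla\phi|\big)\,d\mu\ge\frac c2\int\phi\,d\mu>0,
\]
a contradiction.\fin

\subsection{Height functions and their conjugates.}

Let $p_0$ be a point and let $\ka$ be small. On $B_{2\ka}(p_0)$ there are functions $f_e$, smooth in $(e,q)\in S^2\times B_{2\ka}(p_0)$, with $f_{-e}=-f_e$, $f_e(p_0)=0$ and
\be\label{fol}
\dv\xi(q,Df_e)=0,\qquad |Df_e-e|+|\p_e(Df_e-e)|\le C\ka,\qquad |D^2f_e|\le C.
\ee
The first equation says that the level sets, which we call {\it leaves}, are $F$-minimal. To construct $f_e$, dilate by $1/\ka$. The integrand becomes an $O(\ka)$ perturbation of $F(p_0,\cdot)$, for which planes are minimal and have an invertible Dirichlet Jacobi operator. The implicit function theorem gives an $F$-minimal graph with zero boundary values over the disc of radius $4$ centered at $te$ in the plane $\{e\cdot q=t\}$, $|t|\le 3$. These graphs depend smoothly on $(e,t)$ and are the leaves.

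We write $u_e=f_e\circ\bP$, and we set
\[
X_e=F(p_0,e)\,\frac{\xi(q,Df_e)}{F(q,Df_e)}\,.
\]
We claim that
\be\label{quad}
T_{X_e}\cdot\nabla u_e\ge c|\nabla u_e|^2,\qquad |T_{X_e}|\le C|\nabla u_e|,\qquad |h_{X_e}|\le C|\nabla u_e|^2 .
\ee
The first two bounds are (\ref{ell}). For the third, let $\omega$ be the closed $2$-form whose value on a plane with normal $n$ is $\xi(q,Df_e)\cdot n$. The flow $\varphi_t$ of $X_e$ preserves $\omega$, because $\iota_{X_e}\omega=0$. It maps leaves to leaves, because $X_e\cdot Df_e$ is constant. So $\varphi_t^*F-\omega=\varphi_t^*(F-\omega)$ is nonnegative and vanishes on the oriented tangent planes of the leaves. Its $t$-derivative $h_{X_e}$ therefore vanishes to second order on these planes, and by evenness on the opposite ones.

Testing (\ref{var}) with ${\bf 1}_V(u_e-t)_+$, and using (\ref{quad}) and $|u_e|\le C\ka$, we obtain the {\it maximum principle}
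\be\label{mp}
\min_{\p V}u_e\le u_e\le\max_{\p V}u_e\quad\mbox{ on every open $V\Subset\Sigma$ with }\bP(\overline V)\subset B_\ka(p_0).
\ee

A {\it $\ka$-disc} is an open topological disc $\Om\Subset\Sigma$ with $\bP(\overline\Om)\subset B_\ka(p_0)$ for some $p_0$. We denote by $\Om^*$ the open set of points whose class is contained in $\Om$. A bounded measurable field $T\perp n$ on $\Om$ is {\it divergence free} if $\int T\cdot\nabla\phi\,d\mu=0$ for all admissible $\phi$ supported in $\Om$.

\begin{Lm}\label{lm-hb}
For a suitable constant $C_0$, the convex set $\cT_e$ of divergence free fields on $\Om$ with $|T-T_{X_e}|\le C_0\ka|\nabla u_e|$ is not empty.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-hb}.} Test (\ref{var}) with $|\phi|u_e$. By (\ref{quad}) we get
\[
\Big|\int h_{X_e}\phi\,d\mu\Big|\le C\int|\phi||\nabla u_e|^2d\mu\le C_0\ka\int|\nabla\phi||\nabla u_e|\,d\mu .
\]
The Hahn--Banach theorem gives a field $\gamma$ with $|\gamma|\le C_0\ka|\nabla u_e|$ and $\int h_{X_e}\phi\,d\mu=\int\gamma\cdot\nabla\phi\,d\mu$. Take $T=T_{X_e}+\gamma$.\fin

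For small $\ka$, the fields of $\cT_e$ satisfy the first two bounds of (\ref{quad}). To a field $T$ we attach the $1$-form
\[
\sigma=\theta\,(n\times T)\cdot d\bP,\qquad\mbox{so that}\qquad d\phi\wedge\sigma=T\cdot\nabla\phi\,d\mu .
\]
We do not know that $\sigma$ is closed in the sense of distributions. It has nevertheless a primitive along level curves. By (\ref{mp}), almost every level set $\{u_e=t\}$ is a locally rectifiable curve separating $\{u_e<t\}$ from $\{u_e>t\}$, and we orient it as the boundary of the first set. This fact is recalled in the appendix, where the next proposition is proved.

\begin{Prop}\label{prop-stream}
Let $T$ be divergence free on a $\ka$-disc $\Om$. There is a continuous function $v$ on $\Om^*$ with the following properties. For every $e$ and almost every $t$, $v$ is locally absolutely continuous on the curve $\{u_e=t\}\cap\Om^*$, and $dv=\sigma$ along it. If $U_{4r}(x)\Subset\Om$, then
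\be\label{osc}
\osc_{U_r(x)}v\le C\,\|T\|_{L^\infty(U_{4r}(x))}\,\frac{\mu(U_{4r}(x))}{r}\,.
\ee
For $x,y$ in the same component of $\Om^*$, the number $v(y)-v(x)$ is determined by $T$. It is linear in $T$, and weakly-$*$ continuous on bounded sets.
\end{Prop}

Integrating by parts along the level curves, we get for every $e$ and every continuous $\phi\in W^{1,2}$ with compact support in $\Om^*$
\be\label{ibp}
\int v\;du_e\wedge d\phi=-\int\phi\;T\cdot\nabla u_e\,d\mu .
\ee
When $T\in\cT_e$ we call $w=u_e+iv$ a {\it conjugate pair of direction $e$}. In this case $v$ is strictly increasing along almost every level curve of $u_e$.

\begin{Lm}\label{lm-deg}
Let $w$ be a conjugate pair, let $O\subset\C$ be open and connected, and let $V\Subset\Om^*$ be a component of $w^{-1}(O)$. Then the degree of $w:V\to O$ is at least $1$. For almost every $t$, it is the number of preimages of each point $t+is\in O$.
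\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-deg}.} For almost every $t$, each preimage of $t+is$ lies on an arc which separates the two signs of $u_e-t$ and along which $v$ increases strictly. It is therefore isolated, with local degree $+1$. It remains to see that $u_e$ is not constant on $V$. If it were, $T$ would vanish on $V$. Then $w$ would be constant on $\overline V$ by (\ref{osc}), although $w(\p V)\subset\p O$.\fin

We say that $w$ is {\it simple} on $V$ if this degree is $1$. Then the preimage in $V$ of any connected open subset of $O$ is connected. So is the preimage of any point, and $v$ is injective on $V\cap\{u_e=t\}$ for almost every $t$.

\section{The partial regularity.}

A point of $\Sigma$ is {\it regular} if, near it, $\bP$ is a smooth $F$-minimal immersion and $\theta$ is constant. We denote by $\cR$ the open set of regular points. A {\it Lebesgue point} will mean a point where $\bP$ is differentiable with nonzero differential, and which is an $L^2$ Lebesgue point of $d\bP$. Continuous $W^{1,2}$ functions of two variables satisfying the maximum and minimum principles are differentiable almost everywhere. So by (\ref{mp}), $\mu$-almost every point is a Lebesgue point, and every $U_r(x)$ contains one.

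We shall use the constancy theorem in the following form. If an $F$-stationary rectifiable varifold is carried by a connected smooth surface $L$, its density is constant. Indeed $h_X=\dv_L(FX)$ for $X$ tangent to $L$.

Consider $\ka_k$-discs $\Om_k$ with $\ka_k\to0$, whose images converge to a point $p_0$. Consider points $x_k$ and radii $r_k$ such that, for each $K$, $U_{Kr_k}(x_k)\Subset\Om_k$ for large $k$. Put
\[
\bP_k=\frac{\bP-\bP(x_k)}{r_k},\qquad \mu_k=\frac{\mu}{r_k^2},\qquad U^k_\eta(y)=U_{\eta r_k}(y),\qquad U^k_K=U^k_K(x_k).
\]
Let $\Pi$ be a plane through the origin and let $\pi$ be the orthogonal projection onto $\Pi$. The sequence has {\it one sheet} over $a\in\Pi$ if the following holds along any subsequence: whenever $y_k,y_k'\in U^k_K$ and $\bP_k(y_k),\bP_k(y'_k)\to a$, then for each $\eta>0$ we have $y_k'\in U^k_\eta(y_k)$ for large $k$.

\begin{Lm}\label{lm-eps}
Assume that for every large $K$
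\begin{itemize}
\item[(a)] $\mu_k(U^k_K)$ is bounded;
\item[(b)] $\operatorname{dist}(\bP_k,\Pi)\to0$ uniformly on $U^k_K$;
\item[(c)] over a fixed open disc $\Delta\subset\Pi$ the sequence has one sheet, and $\pi\circ\bP_k:U^k_K\to\Pi$ has degree $\pm1$ for large $k$.
\end{itemize}
Then $x_k$ is regular for large $k$.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-eps}.} We may pass to subsequences. We take $\Pi=\{q_3=0\}$, with normal $e_3$.

\medskip\noindent{\it Step 1: paths can be lifted.} Let $y_k\in U^k_K$, $\bP_k(y_k)\to a$, and let $b\in\Pi$ with $|b-a|<\eta$. We claim that the distance from $b$ to $\bP_k(U^k_{2\eta}(y_k))$ tends to $0$. Suppose it stays bounded below. By (b), for a large constant $\Lambda$, the function $g=\Lambda q_3^2-|\pi q-b|^2$ satisfies the assumptions of lemma~\ref{lm-barrier} on these sets for large $k$. But $g\circ\bP_k$ is larger at $y_k$ than on $\p U^k_{2\eta}(y_k)$, a contradiction.

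We now concatenate such steps. Given $\ep>0$ and a polygonal path $\gamma$ in $\Pi$ starting at $a$, there is for large $k$ a path $\tilde\gamma$ starting at $y_k$ with $|\bP_k\circ\tilde\gamma-\gamma|<\ep$. We call it a lift.

\medskip\noindent{\it Step 2: there is one sheet over every point.} Suppose that $\bP_k(y_k),\bP_k(y_k')\to a$ and $y_k'\notin U^k_\eta(y_k)$. We may take $\eta$ small. Choose $b\in\Delta\setminus\{a\}$ and three polygonal arcs from $a$ to $b$, disjoint except at their ends. Lift them from $y_k$ and from $y_k'$, with $\ep\ll\eta$.

Let $A$ be the union of the initial portions, of parameter length $\eta/2$, of the three lifts from $y_k$. Define $A'$ in the same way from $y_k'$. Let $A''$ be the union of short final portions of the lifts from $y_k$, joined near $b$ by means of (c). The connected sets $A,A',A''$ are disjoint. A lift from $y_k$ does not meet $A'$: it stays in $U^k_\eta(y_k)$ until its image has left $B_{0.8\eta}(a)$ for good. Likewise a lift from $y_k'$ does not meet $A$.

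By (c), the two lifts of the $j$-th arc can be joined by a short path over an interior point of this arc lying in $\Delta$. This gives a connected set $C_j$, lying over a thin neighborhood of the $j$-th arc, which avoids $A,A',A''$ and is attached to each of them. The $C_j$ are disjoint. We have found a $K_{3,3}$ minor in the disc $\Om_k$, which is impossible.

Lifting radial segments, we also see that for $s<s'$ and large $k$, the points of $U^k_K$ mapped into $B_s$ belong to $U^k_{s'}$.

\medskip\noindent{\it Step 3: for large $k$, every conjugate pair on $\Om_k$ whose direction lies in $\mathcal E=\{|e\cdot e_3|\le1/2\}$ is simple on an open set containing $U^k_1$.}

It suffices to consider a sequence of pairs whose directions converge to some $e\in\mathcal E$. Subtract the value at $x_k$, divide by $r_k$, and call the result $w_k=u_k+iv_k$. By (a), (\ref{osc}) and lemma~\ref{lm-growth}, the oscillation of $v_k$ on $U^k_\eta(y)$, $y\in U^k_K$, is at most $C_K\eta^\delta$. By steps 1 and 2 we may assume that
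\[
v_k-\bar v\circ\pi\circ\bP_k\to0\quad\mbox{ uniformly on each }U^k_K,
\]
with $\bar v$ continuous on $\Pi$.

Test (\ref{var}) with $X=\xi(p_0,e_3)$ and with $q_3$ times a cut-off function. By (\ref{ell}), (a) and (b), we get $\int_{U^k_K}|n\times e_3|^2d\mu_k\to0$. So any fields in $\cT_{e'}$ converge in the mean to the constant vector $\overline T_{e'}=T_{\xi(p_0,e')}(p_0,e_3)$. These vectors span $\Pi$, since $e'\cdot\overline T_{e'}>0$ for $e'\in\Pi$. The fields being divergence free, the image of $\mu_k$ converges to $\bar\theta\,\cH^2$ on $\Pi$, with $\bar\theta$ constant. Moreover $\bar\theta\ge1$, because the degree $\iota$ in (c) is $\pm1$.

Apply (\ref{ibp}) to $v_k$, to a direction $e'\in\Pi$ and to $\phi={\bf 1}_{U^k_K}\,\chi\circ\pi\circ\bP_k$. The degree formula gives in the limit
\[
\iota\int_\Pi\bar v\;d(e'\cdot q)\wedge d\chi=-\bar\theta\;e'\cdot\overline T_e\int_\Pi\chi\,d\cH^2 .
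\]
Hence $\bar v$ is linear. Since $e\cdot\overline T_e>0$, the map $\bar w=e\cdot q+i\bar v$ is an isomorphism from $\Pi$ to $\C$. Let $O$ be a disc containing $\bar w(\Pi\cap\overline B_1)$. For $K$ and then $k$ large, $w_k$ has degree $\pm1$ on $U^k_K$ over $O$. Lemma~\ref{lm-deg} concludes this step. From now on $k$ is large and fixed.

\medskip\noindent{\it Step 4. Let $x\ne y$ be points of $U^k_1$, with $x$ a Lebesgue point. Let $\Gamma\subset\mathcal E$ be a closed curve, invariant under $e\mapsto-e$, such that $u_e(x)=u_e(y)$ for all $e\in\Gamma$. Then $du_e(x)=0$ for some $e\in\Gamma$.}

The set of pairs $(e,T)$ with $e\in\Gamma$ and $T\in\cT_e$ is compact for the weak-$*$ topology. It projects onto $\Gamma$ with convex fibers, so it is connected. The continuous function $v(y)-v(x)$ changes sign under $(e,T)\mapsto(-e,-T)$, so it vanishes somewhere. We obtain a conjugate pair with $w(x)=w(y)$. By step 3 the fiber of $w$ contains a continuum joining $x$ to $y$. In particular it meets all small circles around $x$.

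Suppose that $du_e(x)\ne0$, and consider $(w(x+r\,\cdot)-w(x))/r$ as $r\to0$. As $x$ is a Lebesgue point, (\ref{osc}) and lemma~\ref{lm-growth} give a locally uniform limit $\bar u+i\bar v$ along a sequence, where $\bar u=du_e(x)$. By (\ref{ibp}), $d\bar u\wedge d\bar v$ is bounded below by a positive constant. So $\bar v$ is strictly monotone on the line $\{\bar u=0\}$, and the limit has no zero on the unit circle. This is a contradiction.

\medskip\noindent{\it Step 5: $\bP_k(U^k_{1/2})$ is a Lipschitz graph.} For $x\in U^k_{1/2}$ consider the open cones
\[
\mathcal C_\lambda=\big\{q\;:\;|\pi(q-\bP_k(x))|<\lambda\,|q-\bP_k(x)|\big\}.
\]
Suppose that $\mathcal C_{1/20}$ contains a point $\bP_k(y_0)$, $y_0\in U^k_1$. This is an open condition, so we may take for $x$ a Lebesgue point. By (\ref{fol}) there is exactly one pair $\pm e$ with $du_e(x)=0$.

Let $y\in U^k_1$ have its image in $\mathcal C_{1/10}$. By (\ref{fol}), the directions $e'$ with $u_{e'}(x)=u_{e'}(y)$ form a symmetric circle contained in $\mathcal E$. By step 4 it contains $e$. So the varifold given by $U^k_1$ is carried, in $\mathcal C_{1/10}\cap B_1$, by the rescaled leaf $L$ of $f_e$ through $\bP_k(x)$. By the constancy theorem its support contains the component of $L\cap\mathcal C_{1/10}\cap B_1$ through $\bP_k(y_0)$. Since $L$ is $C^1$-close to a plane, this component reaches $\{|q_3|>1/4\}$. This contradicts (b).

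\medskip\noindent{\it Step 6: conclusion.} By (c) and step 2 the graph is defined over all of $\Pi\cap B_{1/4}$. By lemma~\ref{lm-barrier} it is a viscosity solution of the equation of $F$-minimal graphs. By (b) it is uniformly close to a smooth solution, namely a leaf of $f_{e_3}$.

Savin's theorem \cite[Theorem 1.1]{Sa} states that a viscosity solution of a $C^2$ elliptic equation, uniformly elliptic near a classical solution, is $C^{2,\alpha}$ in the interior if it is close enough to that solution in $L^\infty$. The threshold depends only on the ellipticity and $C^2$ bounds, which are uniform in $k$. So $\bP_k$ maps $U^k_{1/10}$ into a smooth $F$-minimal graph $L$, with degree $\pm1$.

Two distinct Lebesgue points of $U^k_{1/10}$ cannot have the same image. Otherwise step 4, with $\Gamma=S^2\cap\Pi$, would make $L$ tangent to a nearly vertical leaf, against step 5. By the area and degree formulas, the Jacobian of the map into $L$ has the sign of the degree almost everywhere. This weakly conformal map is thus holomorphic or antiholomorphic. Having degree $\pm1$, it is a diffeomorphism onto its image. Finally $\theta$ is constant by the constancy theorem.\fin

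At a Lebesgue point $x$, lemma~\ref{lm-eps} applies with $x_k=x$, with coordinate discs $\Om_k$ shrinking to $x$ and with $r_k$ much smaller than their radii. Therefore
\be\label{ae}
d\bP=0\quad\mbox{ almost everywhere on }\Sigma\setminus\cR .
\ee
Note also that on $\cR\cap\Om^*$ the function $v$ of proposition~\ref{prop-stream} is locally Lipschitz, with $dv=\sigma$. Indeed, two of the $u_e$ are local coordinates there. In particular a conjugate pair is locally injective near a regular point where $du_e\ne0$.

\section{The Regularity of Target Stationary Maps}

\subsection{The singular classes are countable.}

A class is {\it tame} if it is contained in $\ka$-discs for arbitrarily small $\ka$.

\begin{Lm}\label{lm-tame}
Every class has a neighborhood in which all the other classes are tame.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-tame}.} Let $Z$ be a class, and let $\Sigma_0$ be a compact sub-surface with small image containing $Z$ in its interior. If $V\subset\Sigma_0$ is open and connected and $\bP(\p V)$ has at most two points, then $\bP$ is constant on $V$. Indeed, by (\ref{mp}), $u_e$ is constant on $V$ for two independent directions $e$, so that $d\bP$ has rank at most one and hence vanishes.

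Thus every component of $\Sigma_0\setminus Z$ meets $\p\Sigma_0$, and there are finitely many of them. As $Z$ is connected, they have finitely generated homology by Alexander duality. So $Z$ has a neighborhood $W\subset\Sigma_0$ such that $W\setminus Z$ is a finite union of annuli.

Let $Z'$ be a class contained in one of these annuli. It cannot separate the two ends, since $\bP$ would then be constant between $Z$ and $Z'$. Hence $Z'$ lies in a disc inside the annulus. Take thin neighborhoods of $Z'$ and fill their holes within this disc. By (\ref{mp}) we obtain $\ka$-discs with $\ka$ arbitrarily small.\fin

\begin{Lm}\label{lm-simple}
Let $Z$ be a class contained in a $\ka$-disc $\Om$. For almost every $e$ and every conjugate pair $w$ of direction $e$, there is a neighborhood $V$ of $Z$ such that each point of $V\setminus Z$ lies in an open set on which $w$ is simple.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-simple}.} Let $p=\bP(Z)$. By (\ref{fol}), for $q\ne p$ the equation $f_e(q)=f_e(p)$ can be written locally as $\beta=g(\alpha,q)$, in suitable coordinates $(\alpha,\beta)$ for $e$. For fixed $\alpha$, apply the coarea formula for Sobolev functions \cite{MSZ} to $g(\alpha,\bP)$, on the union of $\Om\setminus\cR$ and of its critical set in $\cR$. By (\ref{ae}) and Fubini's theorem we find that, for almost every $e$, $\cH^1$-almost every point of
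\[
\{u_e=f_e(p)\}\setminus\bP^{-1}(p)
\]
is a regular point with $du_e\neq0$.

Such a point is isolated in its $w$-fiber. So the fiber of $w$ over $w(Z)$ contains no nontrivial continuum outside $\bP^{-1}(p)$. Hence $Z$ is a component of this fiber. For a small disc $O$ around $w(Z)$, the component $V$ of $w^{-1}(O)$ containing $Z$ is then relatively compact in $\Om^*$.

The components of the fibers of $w|_V$ do not separate $\Om$. Indeed, on an enclosed region $u_e$ would be constant by (\ref{mp}), and so would $v$ by (\ref{osc}). By Moore's theorem \cite{Mo}, collapsing these components yields a surface homeomorphic to $V$. The map induced by $w$ on it is light, and it is open by lemma~\ref{lm-deg}. By Sto\"ilow's theorem it is a branched covering, so its branch points are isolated. It remains to shrink $V$.\fin

The next lemma is the heart of the proof.

\begin{Lm}\label{lm-isol}
Every tame class $Z$ has a neighborhood $W$ with $W\setminus Z\subset\cR$.
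\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-isol}.} Suppose not, and let $p_0=\bP(Z)$. Choose $\ka_j$-discs $\Om_j\supset Z$ with $\ka_j\to0$. Choose a finite $1/j$-dense set $E_j\subset S^2$ of directions to which lemma~\ref{lm-simple} applies, and a conjugate pair $w_e=u_e+iv_e$ for each $e\in E_j$. There are a point $z_j^0\notin\cR$ and a radius $\delta_j\to0$ such that each of these pairs is simple near every point of $U_{4\delta_j}(z^0_j)$.

\medskip\noindent{\it Step 1: a curvature estimate.} Give $\cR$ the metric induced by $\bP$, and let $A$ be the second fundamental form. Let $\rho(x)$ be the supremum of the radii of the geodesic balls centered at $x$ which are relatively compact in $\cR$. We claim that
\be\label{curv}
\min\{\rho,\delta_j\}\,|A|\le\ep_j\quad\mbox{ on }\cR\cap U_{3\delta_j}(z_j^0),\qquad\mbox{with }\ep_j\to0 .
\ee
Otherwise the usual point selection gives rescaled discs with $|A|=1$ at the center and $|A|\le2$ on a geodesic ball of fixed radius. They converge smoothly to an $F(p_0,\cdot)$-minimal disc, whose Gauss curvature at the center is negative. Let $e$ be its normal there, and let $e_j\in E_j$ tend to $e$. For large $j$, $u_{e_j}$ has a nondegenerate saddle point in $\cR\cap U_{4\delta_j}(z_j^0)$. On nearby levels two arcs pass close to the saddle, and $v_{e_j}$ takes a common value on them. This contradicts simplicity.

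\medskip\noindent{\it Step 2: a half-plane touching the singular set.} Choose $x_j\in\cR\cap U_{\delta_j/100}(z_j^0)$. For large $j$ we have $\rho_j:=\rho(x_j)<\delta_j$. Indeed, otherwise (\ref{curv}) would show that $U_{\delta_j/10}(x_j)$ is a regular graph, and this set contains $z^0_j$.

There is therefore a unit speed geodesic $\gamma_j:[0,\rho_j)\to\cR$ from $x_j$ which leaves every compact subset of $\cR$. Let $z_j\notin\cR$ be a cluster point of it. The geodesic ball of radius $s$ around $\gamma_j(\rho_j-s)$ lies in $\cR$ and in $U_{2s}(z_j)$. On it $\theta$ is constant, and $|A|\le\ep_j/d$ at distance $d$ from its boundary. In particular $\mu(U_r(z_j))\ge cr^2$ for small $r$.

Let $s_j/\rho_j\to0$. After passing to a subsequence, these balls contain regular graphs $H_j$ on which $(\bP-\bP(z_j))/s_j$ converges smoothly to an open half-plane
\[
H=\{q\in\Pi\;:\;q\cdot\nu>0\},\qquad 0\in\Pi,\quad\nu\in\Pi .
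\]
We call $n_0$ the limit of the normal and $\tau=\nu\times n_0$ the direction of $\p H$.

Let $e_j\in E_j$ tend to $e\ne\pm n_0$. Since $dv=\sigma$ on $\cR$, and in particular along $\gamma_j$, the maps $(w_{e_j}-w_{e_j}(z_j))/s_j$ converge on $H_j$ to a linear isomorphism $\bar w_e:\Pi\to\C$. Its real part is $e\cdot q$, and its imaginary part increases in the direction $n_0\times e$.

Suppose that $s_j$ is so small that each $w_e$, $e\in E_j$, is simple on a set containing $U_{js_j}(z_j)$. Preimages of discs are then connected, and we obtain the following property.

\begin{itemize}
\item[(P)] {\it Let $y_j\in U_{Ks_j}(z_j)$, and suppose that $(w_{e_j}(y_j)-w_{e_j}(z_j))/s_j\to\bar w_e(a)$ with $a\in H$. Then $y_j\in H_j$ for large $j$, and $(\bP(y_j)-\bP(z_j))/s_j\to a$.}
\end{itemize}

\noindent{\it Step 3: the choice of the scale.} For fixed $j$ we have $r^{-3}\mu(U_r(z_j))\to\infty$ as $r\to0$. So there are arbitrarily small radii $r_j$ with
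\be\label{doub}
\mu(U_{Kr_j}(z_j))\le2K^3\mu(U_{r_j}(z_j))\qquad\mbox{for }1\le K\le j .
\ee
Put $m_j=\mu(U_{r_j}(z_j))/r_j\ge cr_j$. By lemma~\ref{lm-growth} we can choose $r_j$ so small that step 2 applies both with $s_j=r_j$ and with $s_j=m_j$. Normalize $v_e(z_j)=0$. By (\ref{osc}) and (\ref{doub}), for $e,e'\in E_j$,
\be\label{vb}
|v_e|\le C_K\,m_j,\qquad|v_e-v_{e'}|\le C_K\,(|e-e'|+\ka_j)\,m_j\qquad\mbox{on }U_{Kr_j}(z_j).
\ee

\noindent{\it Step 4: the area ratio $m_j/r_j$ is bounded.} Suppose it tends to infinity, and use step 2 with $s_j=m_j$. At this scale $\bP(U_{r_j}(z_j))$ shrinks to the origin. So, for $e_j\to e\neq\pm n_0$, the limit values of $(w_{e_j}-w_{e_j}(z_j))/m_j$ on $U_{r_j}(z_j)$ are purely imaginary. By (P) they do not belong to $\bar w_e(H)$.

Fix $e\perp\tau$, $e\ne\pm n_0$, and let $e^\pm$ be the unit vectors proportional to $e\pm\ep\tau$. The numbers $(n_0\times e^\pm)\cdot\nu$ are nonzero and have opposite signs. So one of the sets $\bar w_{e^\pm}(H)$ contains the positive imaginary half-axis, and the other contains the negative one. Take $e_j^\pm\in E_j$ tending to $e^\pm$. On $U_{r_j}(z_j)$, one of the functions $v_{e^\pm_j}$ is then at most $o(m_j)$, and the other is at least $-o(m_j)$. By (\ref{vb}), and since $\ep$ is arbitrary, $v_{e_j}=o(m_j)$ on $U_{r_j}(z_j)$ whenever $e_j\in E_j$ tends to $e$.

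Now $v_{e_j}$ is injective on almost every level of $u_{e_j}$ in this set. Hence
\[
c\int_{U_{r_j}(z_j)}|\nabla u_{e_j}|^2d\mu\le\int dt\int_{U_{r_j}(z_j)\cap\{u_{e_j}=t\}}dv_{e_j}\le C\,r_j\,o(m_j)=o\big(\mu(U_{r_j}(z_j))\big).
\]
For two independent directions $e,e'\perp\tau$, the sum $|n\times e|^2+|n\times e'|^2$ is bounded below. Adding the two estimates gives a contradiction.

\medskip\noindent{\it Step 5: the blow-up is flat.} We now use step 2 with $s_j=r_j$. By step 4 and (\ref{doub}), assumption (a) of lemma~\ref{lm-eps} holds for $(z_j,r_j)$. Let $y_j\in U_{Kr_j}(z_j)$ have rescaled images converging to $a\in\R^3$.

Take $e$ proportional to $\nu+\lambda n_0$, $\lambda\in\R$. Then $\bar w_e(H)$ is the whole half-plane $\{\operatorname{Re}>0\}$, and $v_{e_j}(y_j)/r_j$ is bounded by (\ref{vb}). So if $a\cdot(\nu+\lambda n_0)>0$ for some $\lambda$, (P) shows that $y_j\in H_j$ and $a\in H$. Such a $\lambda$ exists if $a\notin\Pi$, and also if $a\in H$.

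Therefore $a\in\Pi$ in all cases, and only the graph $H_j$ lies over $H$. These are assumptions (b) and (c). Lemma~\ref{lm-eps} shows that $z_j$ is regular, a contradiction.\fin

\subsection{Proof of theorem~\ref{th-1}.}

The set $\Sigma\setminus\cR$ is closed and is a union of classes. By lemmas~\ref{lm-tame} and~\ref{lm-isol} these classes are countably many.

\medskip\noindent{\it Step 1: test functions on the domain.} Let $\Om$ be a coordinate disc with small image, and let $\zeta\in C_c^\infty(\Om)$. By lemma~\ref{lm-growth}, for every $p$,
\be\label{os}
\mu\big(\Om\cap\bP^{-1}(B_s(p))\big)=o(s)\qquad\mbox{as }s\to0.
\ee
So there are cut-off functions $\chi_l$, vanishing near the countable compact set $\bP(\overline\Om\setminus\cR)$, with $\chi_l\circ\bP\to1$ $\mu$-a.e. and $\int_\Om|D\chi_l|\circ\bP\,d\mu\to0$. The functions $\zeta\,\chi_l\circ\bP$ are supported in $\cR$, hence admissible. Thus (\ref{var}) holds for $\zeta$, and by approximation for all bounded $\phi\in W^{1,2}_0(\Om)$.

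We repeat the proof of lemma~\ref{lm-hb} with these test functions. It gives $T\in\cT_e$ for which $\sigma$ is closed in the sense of distributions. So $\sigma=dv$ with $v\in W^{1,2}(\Om)$, and $w_e=u_e+iv$ satisfies $|dw_e|^2\le C\det dw_e$. The maps $w_e$ are thus uniformly quasiregular, with bounded energy. See \cite{AIM} for the properties of such maps.

\medskip\noindent{\it Step 2: classes are points.} Suppose that a class $Z$, with image $p$, is a nontrivial continuum. Take $\Om$ centered at a point of $\p Z$, and $e$ such that $u_e$ is nonconstant on $\Om$. By Sto\"ilow's factorization, the level set $\{u_e=t\}$, $t=f_e(p)$, is a locally finite union of arcs along which $dv$ is a positive measure of full support. The class $Z$ contains a sub-arc of one of them. For continuous compactly supported $\phi\in W^{1,2}(\Om)$ we have
\[
\int_{\{u_e=t\}}\phi\,dv=\int_{\{u_e<t\}}d\phi\wedge dv .
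\]
Take $\phi=\zeta\,(1-|\bP-p|/s)_+$, with $\zeta\ge0$ positive on the sub-arc. The left side stays above a positive constant as $s\to0$. The right side tends to $0$ by (\ref{os}). This is a contradiction.

All classes are therefore points, hence tame. By lemma~\ref{lm-isol}, $\Sigma\setminus\cR$ is discrete. So $\cR$ is connected and $\theta$ is constant.

\medskip\noindent{\it Step 3: the total curvature is finite.} Let $\Om$ be a small coordinate disc centered at a singular point $z=0$ and containing no other, and let $\Om'\Subset\Om$ be concentric. If some $u_e$ is constant, $\bP(\Om)$ lies in a leaf and $A$ is bounded. Otherwise, by the compactness of quasiregular maps and Hurwitz's theorem, the number of branch points of $w_e$ in $\Om'$ is bounded independently of $e$. So is the number of nondegenerate saddles of $u_e$.

For $y\in\Om\setminus\{0\}$ let $e(y)$ be the direction for which $Df_e(\bP(y))$ is a positive multiple of $n(y)$. Let $A_0(y)$ be the second fundamental form of the corresponding leaf, which is bounded. The Jacobian of $y\mapsto e(y)$ for the induced metric is comparable to $|\det(A-A_0)|$. The two surfaces are tangent and $F$-minimal, so $\operatorname{tr}(D^2_nF\,(A-A_0))=0$. Hence $-\det(A-A_0)\ge c|A-A_0|^2$, and the preimages of a regular value $e$ are nondegenerate saddles of $u_e$. The area formula gives $\int_{\Om'}|A|^2d\mu<\infty$.

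\medskip\noindent{\it Step 4: the branch points.} Embed $N^3$ isometrically in a Euclidean space. By \cite[Theorem 3.1]{KL}, a conformal immersion of the punctured disc with finite area and finite total curvature is of class $W^{2,2}$ across $0$. Its conformal factor is $|z|^m$ times a positive continuous function, with $m\ge0$ an integer, and its density at $0$ is $m+1$.

In the chart, $n\in W^{1,2}$, and the equation $\operatorname{tr}(D_n^2F\,A)=O(1)$ gives
\[
|dn|^2\le-C\,n\cdot(\p_1n\times\p_2n)+C .
\]
Let $E(r)$ be the Dirichlet energy of $n$ on a disc of radius $r$ close to $0$. Let $\bar n$ be the mean of $n$ on the annulus of radii $r$ and $2r$, and let $\tilde n$ be $n-\bar n$, cut off in this annulus. The integral of $\bar n\cdot(\p_1\tilde n\times\p_2\tilde n)$ vanishes. By Wente's inequality, the integral of $\tilde n\cdot(\p_1\tilde n\times\p_2\tilde n)$ is at most $CE(2r)^{3/2}$ in absolute value. Hence
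\[
E(r)\le C\big(E(2r)-E(r)\big)+CE(2r)^{3/2}+Cr^2 .
\]
Since $E$ is small, it decays like a power of $r$, and $n$ is H\"older continuous by Morrey's lemma.

Near $0$ the projection onto the limit tangent plane is then a covering of a punctured disc, of degree $m+1$. If $m=0$, the image is a $C^{1,\alpha}$ $F$-minimal graph, hence smooth, and the point would be regular. Thus $m\ge1$, and theorem~\ref{th-1} is proved.\hfill$\Box$

\subsection{Proof of theorem~\ref{th-2}.}

Take $p_0=p$, and a small $r$ such that $M$ is transversal to $\p B_r(p)$. We may assume that the part of $M$ in $B_{2r}(p)$ is planar. The part $M_r$ in $\overline B_r(p)$ has compact boundary.

For $\eta>0$ the function $(u_e-\eta)_+$ has compact support in $M_r$. The first variation formula, with its boundary term, and (\ref{quad}) bound $\int_{\{u_e>\eta\}}|\nabla u_e|^2$ independently of $\eta$. Using this for $\pm e$ and $\pm e'$, with $e,e'$ independent, we see that $M_r$ has finite area.

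The field (\ref{Y}) is Lipschitz and vanishes at $p$. It can therefore be cut off near $p$ with an error tending to zero. So the proof of lemma~\ref{lm-growth} applies to $M_r$, and its area in $B_s(p)$ is $o(s)$.

By Koebe's theorem, each component $M'$ of $M_r$ embeds conformally in the Riemann sphere, with smooth boundary curves. Let $\Sigma$ be the complement of the closed discs lying beyond these curves. Extend the immersion by the constant $p$ on $\Sigma\setminus M'$. By properness we obtain a continuous proper map $\bP:\Sigma\to B_r(p)$. It belongs to $W^{1,2}$, as one sees by collapsing $B_\eta(p)$ to $p$ and letting $\eta\to0$, and it is weakly conformal. Each sub-domain is stationary away from $p$ and from the image of its boundary. The bound $o(s)$ removes the point $p$. Hence $(\bP,1)$ is target stationary.

By (\ref{mp}) every component has nonempty boundary, so there are finitely many components. Theorem~\ref{th-1} applies to each of them. It shows that $\Sigma\setminus M'$ is finite and that $\bP$ is a branched immersion.

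Suppose that $M$ is embedded. Near $p$ each disc is an $(m+1)$-valued graph over its tangent plane. Its sheets are ordered by height, which forces $m=0$. Two smooth $F$-minimal discs through $p$ meet at other points, either by transversality or by the strong maximum principle. So there is at most one disc.\hfill$\Box$

\appendix
\renewcommand{\thesection}{A}
\section{Appendix}

\noindent{\bf Proof of proposition~\ref{prop-stream}.}

\medskip\noindent{\it Good levels.} Ntalampekos \cite{Nt} proved the following. If a continuous Sobolev function on a planar domain satisfies the maximum and minimum principles, then almost every level set is an embedded one-dimensional topological submanifold of locally finite length. We apply this to $u=u_e$ on $\Om$.

By (\ref{mp}) such a level contains no closed curve. Local extremal values are countable, so for almost every $t$ the function $u-t$ has opposite signs on the two sides of the level. By the coarea formula and smooth approximation, for almost every $t$, $\bP$ is absolutely continuous along the level and obeys the chain rule, and $du\ne0$ almost everywhere on it. In particular $\bP$ is nonconstant on every sub-arc. Moreover $\int\psi(u)\,du\wedge\sigma=\int\psi(t)\int_{\{u=t\}}\sigma\,dt$, and the same holds with cut-off functions.

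We call the level {\it good} if all this holds, and if $t$ is a Lebesgue point, for the weak topology, of the measures induced by $\sigma$ and $|\sigma|$ on the levels. Given countably many good levels, almost every level of any $u_e$ meets each of them in a locally finite set, because $u_e$ is absolutely continuous along them. We call such levels {\it compatible}.

\medskip\noindent{\it The primitive on a grid.} Finitely many compatible good levels $\{u_{e_l}=t_l\}$ form a locally finite graph. Each of its curves goes to $\p\Om$ in both directions, so its faces $V\Subset\Om$ have connected boundary. Test the divergence free condition with
\[
{\bf 1}_V\prod_l\min\{1,|u_{e_l}-t_l|/\ep\}
\]
and let $\ep\to0$. The measures $|\sigma|$ on the curves have no atoms, so the vertices do not contribute, and we get $\int_{\p V}\sigma=0$. As $\Om$ is a disc, every cycle of the graph is a sum of such boundaries. So $\sigma$ has a primitive on the graph.

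Let $e_1,e_2,e_3$ be the coordinate directions. The functions $f_{e_i}$ form a bi-Lipschitz system of coordinates. Choose inductively a countable compatible family of good levels of the $u_{e_i}$, meeting the following countably many requirements. For each rational ball, each component $V\Subset\Om$ of its preimage, each $i$ and each rational interval $I$, the family contains a level $t\in I$ with
\[
\int_{V\cap\{u_{e_i}=t\}}|\sigma|\le C\,\|T\|_{L^\infty(V)}\,\mu(V)/|I| .
\]
Let $G$ be the union of the family, and let $v$ be a primitive of $\sigma$ on $G$.

\medskip\noindent{\it The oscillation.} Let $U_{2\rho}(y)\Subset\Om$. By our choice there is a finite subfamily $G(y,\rho)$ whose cells meeting $B_\rho(\bP(y))$ have diameter less than $\rho/100$, and such that
\[
\int_{G(y,\rho)\cap U_\rho(y)}|\sigma|\le C\,\|T\|_{L^\infty(U_{2\rho}(y))}\,\mu(U_{2\rho}(y))/\rho .
\]
The boundaries of the faces adjacent to a connected set form a connected set. So any two points of $G(y,\rho)$ in $U_{3\rho/4}(y)$ are joined by a path of $G(y,\rho)$ inside $U_\rho(y)$. The same holds for any finite family containing $G(y,\rho)$.

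Let $y\in G$ and $\rho_j=2^{-j}\rho$. Follow the curve through $y$ until it meets $G(y,\rho_j)$, at a point $y_j\in U_{\rho_j/50}(y)$. Since $\bP$ is nonconstant on sub-arcs, $y_j\to y$ along the curve, and $v(y_j)\to v(y)$. Join $y_j$ to $y_{j+1}$ in $G(y,\rho_j)\cup G(y,\rho_{j+1})$, inside $U_{\rho_{j+1}}(y)$. Lemma~\ref{lm-growth} gives
\[
|v(y_j)-v(y_{j+1})|\le C\,2^{-j\delta}\,\|T\|_{L^\infty(U_{2\rho}(y))}\,\mu(U_{2\rho}(y))/\rho .
\]
Now let $y,y'\in G\cap U_r(x)$, and take $\rho=r$. Sum these estimates for $y$ and for $y'$, and join the points $y_0$ and $y'_0$ to the grid $G(x,2r)$ and then to each other. We obtain (\ref{osc}) on $G$.

The set $G$ meets every $U_r(x)\Subset\Om$, and the right side of (\ref{osc}) tends to $0$ with $r$ by lemma~\ref{lm-growth}. So $v$ extends to a continuous function on $\Om^*$ satisfying (\ref{osc}).

For any $e$, almost every level of $u_e$ can be added to the family. The primitive of $\sigma$ along this level agrees with $v$ at its points in $G$, which are dense in it. By continuity it agrees with $v$ everywhere on the level.

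\medskip\noindent{\it The dependence on $T$.} By (\ref{osc}) and lemma~\ref{lm-growth}, $v(y)-v(x)$ is approximated by the integral of $\sigma$ along a path in a generic finite grid of small mesh. The error is small uniformly for bounded $T$. This shows that $v(y)-v(x)$ is determined by $T$ and is linear in $T$.

If $T_k$ is bounded and tends to $0$ in $L^1(\mu)$, then along a subsequence $\int|\sigma_k|\to0$ on almost every level. So the functional is continuous for the $L^1$ norm on bounded sets. By Mazur's lemma it is weakly-$*$ continuous on them.\hfill$\Box$

\end{document}
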